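\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{Sharp phase transition and local uniqueness\\ for strongly correlated Gaussian percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
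We study the excursion sets of a smooth Gaussian field $f=q\star W$ on $\R^d$, $d\ge2$, with $q$ non-negative and symmetric. Severo proved that the phase transition is sharp when $q$ decays with exponent $\beta>d$, and conjectured the same, with explicit rates of connection and disconnection, for all $\beta>d/2$. We prove this conjecture. In fact a logarithmic decay of the $L^2$ tail of $q$ suffices, and our logarithmic exponent is optimal. We also prove local uniqueness in the whole supercritical phase. It holds without sprinkling if the spectral density is bounded below near the origin, which covers the Bargmann--Fock field and all Cauchy fields. The proof is an interpolation with a finite-range field, in which Gaussian isoperimetry replaces local surgeries.
\end{abstract}

\section{Introduction}

A phase transition is called sharp when the behaviour seen at extreme values of the parameter persists up to the critical point. For Bernoulli percolation this is due to Menshikov \cite{Men} and Aizenman and Barsky \cite{AB} below criticality, and to Grimmett and Marstrand \cite{GM} above it. For excursion sets of smooth Gaussian fields, sharpness was first obtained in the plane \cite{RV,MV,MRV}. Severo \cite{Sev} proved it in every dimension for $f=q\star W$, where $q\ge0$ is symmetric and decays with exponent $\beta>d$. He conjectured that $\beta>d/2$ is enough, predicted the corresponding rates of decay, and asked for a proof of local uniqueness in the supercritical phase.

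For $\beta\le d$ the covariance need not be integrable, and the known results in dimension $d\ge3$ are partial. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} settled the case of the discrete Gaussian free field. Muirhead \cite{Mui} proved the subcritical half of sharpness, with no sign condition, for fields that have a finite-range decomposition. Real-analytic fields have no such decomposition, and he left their case open. Precise rates were found by Muirhead and Severo \cite{MS} for connection and by Chiarini, Muirhead and Nitzschner \cite{CMN} for disconnection. These rates hold in strongly off-critical regimes, which are conjectured there to extend to the critical point. Finally, even for the Bargmann--Fock field, fast decay of the diameter of bounded supercritical clusters has been available in only part of the supercritical phase, and it is taken as a hypothesis in recent limit theorems \cite{McA,CLSX}.

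In this paper we prove Severo's conjecture and local uniqueness, under a decay condition much weaker than $\beta>d/2$.

\subsection{Gaussian percolation and sharp phase transition}

Let $d\geq 2$, let $W$ be white noise on $\R^d$, and let $f=q\star W$, whose covariance kernel is $\kappa=q\star q$. We write $|\cdot|$ for the supremum norm and $B_R=[-R,R]^d$. Set
\[
\cE(\ell):=\{f+\ell\ge0\},\qquad \ell_c:=\sup\{\ell:\ \cE(\ell)\text{ a.s.\ has no unbounded component}\}.
\]

\begin{assumption}\label{ass}
The function $q$ is not identically zero, and
\begin{enumerate}[(i)]
\item $q\in C^3(\R^d)$, and $q$ and its derivatives of order at most $3$ are in $L^2$;
\item $q$ is invariant under sign changes and permutations of the coordinates;
\item $q\ge0$;
\item there are $\gamma>1$ and $C<\infty$ such that $\int_{|x|>N}(q^2+|\nabla q|^2)\le C(\log N)^{-\gamma}$ for all $N\ge2$.
\end{enumerate}
\end{assumption}

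Conditions (i)--(iii) are those of \cite{Sev}. Condition (iv) holds if $|q|+|\nabla q|=O(|x|^{-\beta})$ for some $\beta>d/2$. We call a quantity \emph{negligible} (in $R$) if it is $O(R^{-\lambda})$ for every $\lambda>0$. Put
\[
\bar\kappa(r):=\sup_{|x|\ge r}\kappa(x),\qquad \Psi_m(R):=\frac{R^m}{\int_0^Rr^{m-1}\bar\kappa(r)\,dr}.
\]

\begin{theorem}[Sharp phase transition]\label{thm:sharp}
Under Assumption~\ref{ass}, $\ell_c$ is finite and the following holds.
\begin{itemize}
\item For $\ell<\ell_c$, the probability $\P[B_1\lr\partial B_R\text{ in }\cE(\ell)]$ is negligible. Moreover there is $c=c(\ell)>0$ such that, for large $R$,
\begin{equation}\label{eq:sub}
\P[B_1\lr\partial B_R\text{ in }\cE(\ell)]\le e^{-c\Psi_1(R)}.
\end{equation}
\item For $\ell>\ell_c$, the set $\cE(\ell)$ a.s.\ percolates in $\R^2\times[0,M]^{d-2}$ for some $M=M(\ell)$. Moreover there is $c=c(\ell)>0$ such that, for large $R$,
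\begin{equation}\label{eq:sup}
\P[B_R\nlr\infty\text{ in }\cE(\ell)]\le e^{-c\Psi_{d-1}(R)}.
\end{equation}
\end{itemize}
Each bound is optimal up to the value of $c$ if $\kappa(x)\asymp(1+|x|)^{-\alpha}$ for some $\alpha>0$, or if the corresponding $\Psi_m(R)$ is of order $R^m$.
\end{theorem}

If $\kappa(x)\asymp(1+|x|)^{-\alpha}$, then
\[
\Psi_m(R)\asymp\begin{cases}R^\alpha&\text{if }\alpha<m,\\ R^m/\log R&\text{if }\alpha=m,\\ R^m&\text{if }\alpha>m.\end{cases}
\]
For $q\asymp(1+|x|)^{-\beta}$ and $d/2<\beta<d$ we have $\alpha=2\beta-d$, while for $\beta\ge d$ we have $\Psi_1(R)\asymp R$ and $\Psi_{d-1}(R)\asymp R^{d-1}$. These are exactly the rates conjectured in \cite{Sev}. If $q$ is only bounded above by $C|x|^{-\beta}$, we get the conjectured upper bounds on the probabilities.

For $\ell\le\ell'$, let $U_R(\ell,\ell')$ be the event that $\cE(\ell)\cap B_R$ has a cluster of diameter at least $R$, and that all its clusters of diameter at least $R/10$ are connected to each other in $\cE(\ell')\cap B_{2R}$.

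\begin{theorem}[Local uniqueness]\label{thm:uniq}
Under Assumption~\ref{ass}, $1-\P[U_R(\ell,\ell')]$ is negligible for all $\ell'>\ell>\ell_c$. Suppose also that the spectral density $|\hat q|^2$ is bounded below by a positive constant near the origin. Then the same holds for $\ell'=\ell>\ell_c$, and
\[
\P[B_1\text{ meets a bounded cluster of }\cE(\ell)\text{ of diameter at least }R]\quad\text{is negligible}.
\]
\end{theorem}

The spectral condition holds whenever $q\in L^1$, since $\hat q$ is then continuous and $\hat q(0)>0$. So it holds for every field covered by the theorem of \cite{Sev}, including the Bargmann--Fock field. It also holds if $q$ is a mixture of centred Gaussian kernels, such as $q=(1+\|x\|_2^2)^{-\beta/2}$ with $\beta>d/2$.

\begin{remark}[Cauchy fields]
Both theorems apply to $\kappa(x)=(1+\|x\|_2^2)^{-\alpha/2}$, for all $\alpha>0$ and $d\ge2$. Indeed, the spectral density is $F(\|\xi\|_2^2)$, where
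\[
F(y)=c\int_0^\infty t^{(d-\alpha)/2-1}e^{-1/(4t)-yt}\,dt.
\]
For each $\varepsilon>0$, $F(\varepsilon+\cdot)/F(\varepsilon)$ is the Laplace transform of a generalised inverse Gaussian law, and such laws are infinitely divisible \cite{BH}. Thus $\sqrt F$ is completely monotone, and we may take $q$ to be a mixture of centred Gaussian kernels. Then $\kappa(x)\ge c|x|^dq(x)^2$ and $|\nabla q(x)|\le Cq(x/2)/|x|$, which gives (iv). The rapid decay of $F$ gives (i).
\end{remark}

\begin{remark}
The condition $\gamma>1$ cannot be weakened to $\gamma=1$. The planar field $F_0^1$ of \cite{MS}, with $q(x)\propto(\|x\|_2\log\|x\|_2)^{-1}$ at infinity, satisfies (iv) with $\gamma=1$. It is shown there that its one-arm probability is $R^{-\ell^2/2+o(1)}$ at every subcritical level.
\end{remark}

\begin{remark}
Theorem~\ref{thm:sharp} and \eqref{eq:tube} below show that the auxiliary levels $\ell_c^*$ and $\ell_c^{**}$ of \cite{MS} both equal $\ell_c$. For fields that also satisfy the hypotheses of \cite{MS}, such as Cauchy fields with $\alpha\le1$, the leading constants in the upper and lower bounds of that paper therefore agree in every dimension.
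\end{remark}

\subsection{Comparison in a fictitious regime}

Define
\[
\ell_*:=\sup\big\{\ell:\ \P[B_L\lr\partial B_{2L}\text{ in }\cE(\ell)]\le1/L\text{ for infinitely many integers }L\big\}.
\]
Below $\ell_*$, renormalisation gives fast decay of connections. The task is to show that every $\ell>\ell_*$ is strongly supercritical, and the central step is the following.

\begin{proposition}\label{prop:wall}
Let $\ell>\ell_*$ and let $k,\lambda\ge2$ be integers. There are infinitely many integers $n$ with
\[
\P[B_n\nlr\partial B_{n^k}\text{ in }\cE(\ell)]\le n^{-\lambda}.
\]
\end{proposition}

If this failed, both connecting and disconnecting would have polynomial cost on an interval of levels. We show that $f$ can then be compared with a field of fixed finite range, which contradicts \cite{Sev}. Interpolating in such a fictitious regime is the strategy of \cite{DGRS}, and \cite{Sev} suggests using it for $\beta\le d$. The obstacle is that a pivotal box must be turned into a gain from sprinkling at small cost, with no finite-range decomposition to work with.

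Our solution is Lemma~\ref{lem:piv}. We condition on the white noise outside a larger box. By the FKG inequality, the conditional probabilities of the event and of its complement are both at least the conditional probability of pivotality, up to a polynomial factor. Gaussian isoperimetry then gives the gain directly. Isoperimetry was used earlier to bound resampling influences in \cite{DM,Mui}.

Section~\ref{sec:inter} proves Proposition~\ref{prop:wall}. Section~\ref{sec:glue} turns it into a finite-size criterion by merging clusters, in the spirit of Benjamini and Tassion \cite{BT} and of \cite{DGRS}. Section~\ref{sec:rates} derives the rates, whose interpretation as capacities comes from \cite{GRS,MS,CMN}. Section~\ref{sec:uniq} proves local uniqueness by iterating a fluctuation bound that goes back to \cite{AKN,OS}.

\subsection{Open questions}

Our proof needs (ii) and (iii). In particular it does not cover all the fields of \cite{Mui}, and it says nothing about monochromatic random waves. We do not know whether the spectral condition in Theorem~\ref{thm:uniq} is necessary. The bounds in that theorem are only super-polynomial, and we expect the true rate to be $e^{-c\Psi_1(R)}$.

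\paragraph{Notation.}
We write $B_R(x)=x+B_R$. Clusters are path-connected components, and diameters refer to $|\cdot|$. For a function $g$, the points of $\{g\ge0\}$ are called open, and $g\in\cA$ means that the event $\cA$ holds for this open set. In $\Z^d$, a \emph{path} has nearest-neighbour steps and a \emph{$*$-path} has steps of supremum norm one. An event is \emph{typical} if its complement has negligible probability. Constants $c,C$ may depend on the field and on parameters already fixed, but never on the scale that tends to infinity. Assumption~\ref{ass} is in force throughout.

\section{Local comparison, renormalisation and isoperimetry}

Fix a smooth $\chi:\R^d\to[0,1]$ with the symmetries in (ii), equal to $1$ on $B_{1/4}$ and to $0$ outside $B_{1/2}$. Set
\[
q_N:=q\chi(\cdot/N),\qquad f_N:=q_N\star W,\qquad s_N:=(\log N)^{-(\gamma-1)/4}.
\]
By (iv), the $L^2$ norms of $q-q_N$ and of its gradient are $O((\log N)^{-\gamma/2})$. Dudley's bound and the Borell--TIS inequality give, for large $N$,
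\begin{equation}\label{eq:trunc}
\P\big[\sup\nolimits_{B_1}|f-f_N|>s_N\big]\le\exp\big(-c(\log N)^{(\gamma+1)/2}\big),
\end{equation}
which is negligible. In the same way, (i) shows that $f$ is $C^2$, and that typically $f$ and its first two derivatives are bounded by $\log N$ on $B_1$. By a union bound, both statements remain typical on any box of size polynomial in $N$.

We use three standard facts.
\begin{itemize}
\item \emph{FKG inequality} \cite{Pit}. Increasing events of a continuous Gaussian field with non-negative covariance are positively correlated. If the field has a non-negative white noise kernel, this also applies conditionally on $W$ in any fixed region.
\item \emph{Cameron--Martin formula.} For $h\in L^2$, the law of $W+h$ has density $\exp(W(h)-\|h\|_2^2/2)$. Taking $h=\pm C1_{B_C}$ shows that $B_1\subset\cE(\ell)$ and $B_1\cap\cE(\ell)=\emptyset$ both have positive probability, for every $\ell$.
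\item \emph{Gaussian isoperimetry} \cite{Bor}. If a set of white noise configurations has probability $u$, its enlargement by all $h$ with $\|h\|_2\le\delta$ has probability at least $\Phi(\Phi^{-1}(u)+\delta)$. Here $\Phi$ is the standard normal distribution function.
\end{itemize}
We also need the following special case of the main theorem of \cite{Sev}.

\begin{theorem}[Severo]\label{thm:sev}
Suppose that $q$ has compact support. For $\ell<\ell_c$ and large $R$, $\P[B_1\lr\partial B_R\text{ in }\cE(\ell)]\le e^{-cR}$. For $\ell>\ell_c$ and large $R$, $\P[B_R\nlr\infty\text{ in }\cE(\ell)]\le e^{-cR^{d-1}}$.
\end{theorem}

The next lemma is a sprinkled renormalisation of the kind used in \cite{RS}. We keep track of how the good sites of a path are spread out.

\begin{lemma}[Renormalisation]\label{lem:ren}
For all $K\ge2$ and $s>0$ there is $L_*$ with the following property. Let $L\ge L_*$, and let $G$ be a set of continuous functions on $B_{KL}$ with $\P[f\in G]\ge1-L^{-1/2}$. Call $x\in\Z^d$ \emph{good} if $f(Lx+\cdot)$ is at uniform distance less than $s$ from $G$, and \emph{bad} otherwise. Then, typically in $R$, every $*$-path from $0$ to $\partial B_R$ contains a set $\Gamma$ of good sites with
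\begin{equation}\label{eq:frost}
|\Gamma|\ge cR,\qquad |\Gamma\cap B_u(y)|\le16u\quad\text{for all }y\text{ and all }u\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $n_0=1$, $L_k=Ln_k$, $m_k=\lceil L_k^{1/(40d)}\rceil$, $n_{k+1}=m_kn_k$ and $D=2K+10$. Fix a tolerance $t$. A site $x$ is \emph{$0$-bad} if $f(Lx+\cdot)$ is at distance at least $t$ from $G$. A site $x\in n_{k+1}\Z^d$ is \emph{$(k+1)$-bad} if $n_k\Z^d\cap B_{3n_{k+1}}(x)$ contains two $k$-bad sites at distance at least $Dn_k$. Being $k$-bad depends only on the field in $B_{(K+4)L_k}(Lx)$. For the field $f_{L_k}$, these events are therefore independent at distance $Dn_k$.

Let $t_0=s/2$ and $t_{k+1}=t_k+2s_{L_k}$. As $\log L_k$ grows geometrically, all $t_k$ are less than $s$ when $L$ is large. Let $p_k$ be the probability that $0$ is $k$-bad with tolerance $t_k$. Replacing $f$ by $f_{L_k}$ and then returning to $f$ gives
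\[
p_{k+1}\le(6m_k+1)^{2d}(p_k+e_k)^2+e_k,
\]
where $e_k$ is negligible in $L_k$ by \eqref{eq:trunc}. If $b\ge1/2$, $p_k\le L_k^{-b}$ and $e_k\le L_k^{-3b}$, this yields $p_{k+1}\le L_k^{-3b/2}\le L_{k+1}^{-6b/5}$. With $b=1/2$ we get $p_k\le L_k^{-1/2}$ for all $k$. Applying the same bound for large $k$ with increasing $b$ shows that $p_k$ is negligible in $L_k$.

Now use tolerance $s$. Let $z^{(k)}$ be a point of $n_k\Z^d$ nearest to $z$, and put $n_{-1}=0$ and $\theta_k=\prod_{j<k}(1-(D+3)/m_j)\ge1/2$. We claim that if $z^{(k)}$ is not $k$-bad, then every $*$-path from $z$ to $\partial B_{n_k}(z)$ contains a set $\Gamma$ of good sites such that
\begin{itemize}
\item $\theta_kn_k\le|\Gamma|\le n_k$, and $|y-z|<n_k-2n_{k-1}$ for all $y\in\Gamma$;
\item $|\Gamma\cap B_u(y)|\le16u$ for all $u\ge1$, and $|\Gamma\cap B_u(y)|\le4u$ if also $u\ge n_{k-1}$.
\end{itemize}
For $k=0$ take $\Gamma=\{z\}$. To pass to $k+1$, stop the path on reaching $\partial B_{n_{k+1}}(z)$. For $0\le i\le m_k-3$, let $z_i$ be its last site at distance $in_k$ from $z$. The point $z_i^{(k)}$ is $k$-bad for at most $D+1$ indices. For each other index, the induction hypothesis applied to the path after $z_i$ gives a set
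\[
\Gamma_i\subset\{y:\ in_k\le|y-z|<(i+1)n_k-2n_{k-1}\}.
\]
Let $\Gamma$ be the union of these sets. The first property is immediate. A box $B_u(y)$ meets at most $4u/n_k$ of the $\Gamma_i$ if $u\ge n_k$, at most four if $n_{k-1}\le u<n_k$, and at most one if $u<n_{k-1}$. This gives the second property.

Finally let $n_k\le R<n_{k+1}$. Typically $0$ is neither $k$-bad nor $(k+1)$-bad. If $R\le4Dn_k$, apply the claim at level $k$. Otherwise use the construction above with the indices $i\le R/n_k-3$.
\end{proof}

The following lemma is the main tool of the paper.

\begin{lemma}[Pivotality and sprinkling]\label{lem:piv}
Let $D\ge1$ and $z\in\R^d$. Let $g(x)=m(x)+\int\mathsf k(x,y)W(dy)$ be a continuous field, where $m$ is deterministic and $0\le\mathsf k(x,y)\le q(x-y)1_{|x-y|\le D}$. Let $\cA,\cA_1,\dots,\cA_J,G_1,\dots,G_J$ be increasing events and $\cA_0,G_0$ decreasing events such that
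\[
\cA_0\cap G_0\subset\cA^{\mathsf c},\qquad \cA_j\cap G_j\subset\cA\quad(1\le j\le J).
\]
Suppose that, for $0\le j\le J$, the event $G_j$ is determined by the field in $B_D(z)$ and $\P[g\in G_j]\ge p$. Then, for every continuous $\zeta\ge1_{B_{3D}(z)}$ and every $\varepsilon\in(0,1]$,
\[
\P[g+\varepsilon\zeta\in\cA]-\P[g\in\cA]\ge c\,\varepsilon\,\frac pJ\,\P\big[g\in\cA_0\cap(\cA_1\cup\dots\cup\cA_J)\big],
\]
where $c>0$ depends only on $\|q\|_2$.
\end{lemma}

\begin{proof}
Condition on $W$ outside $B_{2D}(z)$. Let $u$ and $v$ be the conditional probabilities of $\cA$ and of $\cA_0\cap\bigcup_{j\ge1}\cA_j$. The $G_j$ are independent of the conditioning. Some $\cA_j$ with $j\ge1$ has conditional probability at least $v/J$, so FKG gives $u\ge pv/J$. Likewise $\cA_0$ has conditional probability at least $v$, so $1-u\ge pv$.

Adding to $W$ a function supported in $B_{2D}(z)$, with $L^2$ norm at most $\varepsilon/\|q\|_2$, changes $g$ by at most $\varepsilon\zeta$ at every point. By isoperimetry, the conditional probability of $\{g+\varepsilon\zeta\in\cA\}$ is at least
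\[
\Phi\big(\Phi^{-1}(u)+\varepsilon/\|q\|_2\big)\ge u+c\varepsilon\min(u,1-u)\ge u+c\varepsilon pv/J.
\]
Take expectations.
\end{proof}

Let $n\ge1$ be an integer, $z\in\Z^d$ and $a,b\in\Z^d\cap B_{2n}(z)$. Let $G_{a,b}$ be the event that $B_1(a)$ and $B_1(b)$ are entirely open and are joined by an open path in $B_{10n}(z)$. For an increasing event $\cA$ defined in terms of clusters, let $\cA^{a,b}$ be the event that $\cA$ holds once $B_1(a)$ and $B_1(b)$ are declared open and connected to each other. Then $\cA^{a,b}$ is increasing. Also $\cA^{a,b}\cap G_{a,b}\subset\cA$, provided that $\cA$ allows connections in all of $B_{10n}(z)$. The next bound is a classical reflection argument, also used in \cite{DGRS}.

\begin{lemma}\label{lem:two}
If $\ell>\ell_*$ and $n$ is large, then $\P[f+\ell\in G_{a,b}]\ge n^{-C_0}$ for all such $a,b$, where $C_0=4d^2+1$.
\end{lemma}

\begin{proof}
The definition of $\ell_*$ and a union bound give $\P[B_1\lr\partial B_L]\ge cL^{-d-1}$ for all integers $L\ge1$. By symmetry and another union bound, some $y\in\Z^d\cap\partial B_L$ with $y_1=L$ satisfies $\P[B_1\lr B_1(y)\text{ in }B_L]\ge cL^{-2d}$. Reflect this event in the hyperplane $\{x_1=L\}$, require $B_1(y)$ to be open, and use FKG. This joins $B_1$ to $B_1(2Le_1)$ with probability at least $cL^{-4d}$. To go from $a$ to $b$, use one such connection in each coordinate direction, together with a bounded number of open unit boxes, and apply FKG again.
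\end{proof}

\section{Interpolation scheme}\label{sec:inter}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Suppose to the contrary that
\begin{equation}\label{eq:fict}
\P[B_n\nlr\partial B_{n^k}\text{ in }\cE(\ell)]>n^{-\lambda}\qquad\text{for all large }n.
\end{equation}
Fix $s>0$ with $\ell-5s>\ell_*$. We consider events $\cA=\{B_\rho\lr\partial B_R\}$, where $R$ is an integer and $1\le\rho\le R/2$.

\medskip\noindent\textbf{Step 1:} \emph{From range $N$ to range $N^2$.}
Let $N$ be a large integer, $M=N^2$ and $D=(2M)^k$. Let $(N',N'')$ be either $(N,M)$ or $(M,N)$. We claim that, if $R>4D$ and $t\in[\ell-4s,\ell-2s]$, then
\begin{equation}\label{eq:step}
\P[f_{N'}+t\in\cA]\le\P[f_{N''}+t+3s_N\in\cA].
\end{equation}
How large $N$ must be does not depend on $\rho$, $R$ or $t$.

Enumerate $\Z^d\cap B_R$ as $z_1,z_2,\dots$. Let $\psi_i(x)=\prod_{j}(1-|x_j-(z_i)_j|)_+$, so that $\sum_i\psi_i=1$ on $B_R$. Choose continuous $\zeta_i$ with $1_{B_{3D}(z_i)}\le\zeta_i\le1_{B_{4D}(z_i)}$, and let $\varepsilon=s_N(10D)^{-d}$. Starting from $g_0=f_{N'}+t$, define
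\[
\tilde g_i:=g_{i-1}+\psi_i\,(f_{N''}-f_{N'}+2s_N),\qquad g_i:=\tilde g_i+\varepsilon\zeta_i.
\]
The last field is at most $f_{N''}+t+3s_N$ on $B_R$. It thus suffices to show that $\P[g_i\in\cA]\ge\P[g_{i-1}\in\cA]$ for each $i$.

Let $B=B_{2M}(z_i)$. Let $\cA_0$ be the event that $\cA$ fails when $B$ is declared closed. Let $\mathrm{Piv}$ be the event that $\cA_0$ holds and that $\cA$ holds when $B$ is declared open. This event is the same for $g_{i-1}$ and $\tilde g_i$, and it does not depend on $W$ in $B_M(z_i)$. If $g_{i-1}\in\cA$ and $\tilde g_i\notin\cA$, then $\mathrm{Piv}$ occurs and $\sup_{B_1(z_i)}|f_M-f_N|>2s_N$. The latter event depends only on $W$ in $B_M(z_i)$. Hence, by \eqref{eq:trunc},
\begin{equation}\label{eq:loss}
\P[g_{i-1}\in\cA]-\P[\tilde g_i\in\cA]\le e_N\,\P[\mathrm{Piv}],
\end{equation}
where $e_N$ is negligible in $N$.

We now apply Lemma~\ref{lem:piv} to $\tilde g_i$. At each point, this field is a convex combination of $f_N$ and $f_M$ plus a deterministic number in $[\ell-4s,\ell-s]$. So its kernel is admissible, and typically
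\begin{equation}\label{eq:sand}
f+\ell-5s\le\tilde g_i\le f+\ell\qquad\text{on }B_D(z_i).
\end{equation}
As increasing events take $\cA^{a,b}$ and $G_{a,b}$, for $a,b\in\Z^d\cap B$. Considering the first and last visits of a path to $B$ shows that $\mathrm{Piv}\subset\cA_0\cap\bigcup_{a,b}\cA^{a,b}$.

As decreasing event take $G_0=\{B\nlr\partial B_D(z_i)\}$. On $\cA_0$, any open path realising $\cA$ meets $B$. It has diameter at least $R/2>2D$, so it also leaves $B_D(z_i)$. Therefore $\cA_0\cap G_0\subset\cA^{\mathsf c}$.

By \eqref{eq:sand}, Lemma~\ref{lem:two} and \eqref{eq:fict}, each of $G_0$ and $G_{a,b}$ has probability at least $N^{-C}$ for $\tilde g_i$. The number of pairs $(a,b)$ and $1/\varepsilon$ are also at most $N^C$. Lemma~\ref{lem:piv} gives
\[
\P[g_i\in\cA]-\P[\tilde g_i\in\cA]\ge N^{-C'}\,\P[\mathrm{Piv}].
\]
For large $N$ this outweighs the loss \eqref{eq:loss}, which proves \eqref{eq:step}.

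\medskip\noindent\textbf{Step 2:} \emph{Comparison with a fixed range.}
Let $N_j=N_0^{2^j}$, with $N_0$ so large that Step 1 applies and $3\sum_js_{N_j}\le s/4$. Given $R$, apply \eqref{eq:step} to $N_0,N_1,\dots$ for as long as the condition $R>4D$ holds. The range $N$ reached in this way is at least $cR^{1/(2k)}$. So $|f-f_N|\le s/4$ on $B_R$, typically in $R$. It follows that, for $|t-(\ell-3s)|\le s/2$,
\begin{equation}\label{eq:comp}
\P[f+t-s/2\in\cA]-e_R\le\P[f_{N_0}+t\in\cA]\le\P[f+t+s/2\in\cA]+e_R,
\end{equation}
where $e_R$ is negligible in $R$.

\medskip\noindent\textbf{Step 3:} \emph{Contradiction.}
Theorem~\ref{thm:sev} applies to $f_{N_0}$. Suppose first that its critical level is less than $t=\ell-5s/2$. The right inequality in \eqref{eq:comp}, with $\rho=n$ and $R=n^k$, then shows that the probability in \eqref{eq:fict} is negligible, which is absurd. Otherwise $f_{N_0}$ is subcritical at $t=\ell-7s/2$. The left inequality, with $\rho=L$ and $R=2L$, then shows that $\P[B_L\lr\partial B_{2L}\text{ in }\cE(\ell-4s)]$ is negligible. This contradicts $\ell-4s>\ell_*$.
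\end{proof}

\section{A finite-size criterion}\label{sec:glue}

Let $L$ be a multiple of an integer $n$. A set \emph{touches} $w\in n\Z^d$ if it meets $B_n(w)$. The \emph{window} of $y\in L\Z^d$ is $n\Z^d\cap B_{2L}(y)$. A set is \emph{dense around $y$} if it touches all but a fraction $5^{-d}$ of the points of this window.

\begin{proposition}\label{prop:crit}
There are integers $k,K$, depending only on $d$, such that the following holds. Let $s>0$ and $\ell-12s>\ell_*$. For infinitely many $n$, and $L=n^k$, with probability at least $1-L^{-1/2}$:
\begin{enumerate}[(a)]
\item $\cE(\ell-9s)\cap B_{KL}$ has a cluster that is dense around $0$;
\item whenever two clusters of $\cE(\ell-5s)\cap B_{(K+1)L}$ touch in common at least half of the window of $0$, they are connected in $\cE(\ell-2s)\cap B_{(K+1)L}$;
\item $f\ge-L$ on $B_L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $C_1=C_0+2d+1$, $k=2C_1+5d$, $J=dk$ and $K=6J+4$. Write $\P_t$ for the law of $f_n+t$. The following is typical in $n$: (c) holds, $|f-f_n|\le s$ on $B_{L^2}$, and
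\begin{equation}\label{eq:thick}
x\in\cE(t)\cap B_{L^2}\quad\Longrightarrow\quad B_{1/n}(x)\subset\{f_n+t+s\ge0\}\qquad\text{for all }t.
\end{equation}

\medskip\noindent\textbf{Step 1:} \emph{A differential inequality.}
Let $\cA$ be an increasing event defined by the clusters of the open set in a box $\Lambda$. Call $w\in n\Z^d$ \emph{pivotal} if $B_{10n}(w)\subset\Lambda$, $\cA$ fails, and $\cA^{a,b}$ holds for some $a,b\in\Z^d\cap B_{2n}(w)$. We claim that, for large $n$ and $t\ge\ell-11s$,
\begin{equation}\label{eq:russo}
\sum_w\P_t[w\text{ is pivotal}]\le n^{C_1}\frac d{dt}\P_t[\cA].
\end{equation}
Apply Lemma~\ref{lem:piv} at $z=w$, with $D=10n$, $\cA_0=\cA^{\mathsf c}$, the sure event as $G_0$, and $\zeta=q_n\star1_{B_{31n}(w)}/\|q_n\|_1$. By Lemma~\ref{lem:two} we may take $p=n^{-C_0}/2$. Letting $\varepsilon\to0$ and using the Cameron--Martin formula gives
\[
\P_t[w\text{ is pivotal}]\le Cn^{C_0+2d}\,\mu(B_{31n}(w)),\qquad \mu(V):=\E[1_{f_n+t\in\cA}W(V)]/\|q_n\|_1.
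\]
The set function $\mu$ is additive, and it is non-negative because $\cA$ is increasing and $q_n\geq 0$. For a large box $V$ it equals $\frac d{dt}\P_t[\cA]$. The boxes $B_{31n}(w)$ have bounded overlap, so summing over $w$ gives \eqref{eq:russo}.

\medskip\noindent\textbf{Step 2:} \emph{Growing a dense cluster.}
In this step clusters are taken in $\Lambda=B_{(3J+2)L}$. Let $\mathcal D$ be the event that some cluster is dense around some $y\in L\Z^d\cap\Lambda$. Let $S(w)$ be the supremum of the Lebesgue volumes of the clusters touching $w$. For $0\le j\le J$, set $V_j=Ln^{j-d}$, $t_j=\ell-11s+jn^{-1/2}$ and
\[
h_j:=\P_{t_j}\big[\mathcal D^{\mathsf c},\ S(w)<V_j\text{ for some }w\in n\Z^d\cap B_{3(J-j)L}\big].
\]
Choose $n$ by Proposition~\ref{prop:wall} at level $\ell-12s$, with an exponent $\lambda$ to be fixed. By \eqref{eq:thick}, a path of $\cE(\ell-12s)$ from $B_n(w)$ to $\partial B_L(w)$ lies in a cluster of $f_n+t_0$ of volume at least $V_0$. Hence $h_0\le L^{d+1}n^{-\lambda}$. We will show that
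\begin{equation}\label{eq:hj}
h_{j+1}\le L^{d+1}\big(h_j+e^{-\sqrt n}\big).
\end{equation}

Fix $w\in n\Z^d\cap B_{3(J-j-1)L}$, and let $y\in L\Z^d$ be nearest to $w$. The window of $y$ lies in $B_{3(J-j)L}$. Let $v\ge2V_j$. Suppose that $\mathcal D$ fails, that $S\ge V_j$ on this window, and that $v-V_j\le S(w)<v$. Let $\cC$ be a cluster of maximal volume touching $w$, and let $T$ be the set of points of the window that it touches.

Either $\cC$ leaves $B_L(w)$, or it has volume at least $V_0$ inside that box. In both cases $|T|\ge cLn^{-2d}$. As $\cC$ is not dense around $y$, the edge-isoperimetric inequality in a discrete cube shows that at least $c|T|^{1/2}\ge n^{C_1+2}$ points of $T$ have a neighbour in the window outside $T$. Such a neighbour is touched by another cluster, of volume at least $V_j$. So all these points are pivotal for $\mathcal D\cup\{S(w)\ge v\}$.

Let $\pi_t(v)=\P_t[\mathcal D^{\mathsf c},\,S(w)<v]$, which is non-increasing in $t$. By \eqref{eq:russo}, for $t\ge t_j$,
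\[
-\partial_t\pi_t(v)\ge n^2\big(\pi_t(v)-\pi_t(v-V_j)-h_j\big).
\]
Integrating gives $\pi_{t+n^{-3/2}}(v)\le\pi_t(v-V_j)+h_j+e^{-\sqrt n}$. Start from $\pi_{t_j}(V_j)\le h_j$ and iterate $n-1$ times to get $\pi_{t_{j+1}}(V_{j+1})\le n(h_j+e^{-\sqrt n})$. A union bound over $w$ proves \eqref{eq:hj}.

Since $V_J$ exceeds the volume of $\Lambda$, we have $h_J=\P_{t_J}[\mathcal D^{\mathsf c}]$. The number $m$ of points of $L\Z^d\cap\Lambda$ depends only on $d$, and we fix $\lambda$ so that $h_J\le L^{-m}$. By FKG, there is one such point $y$ around which a dense cluster exists with probability at least $1-1/L$. Translate $y$ to the origin and note that $t_J\le\ell-10s$. Thus (a) fails with probability at most $2/L$.

\medskip\noindent\textbf{Step 3:} \emph{Merging dense clusters.}
Now take $\Lambda=B_{(K+1)L}$. Let $F$ be the intersection of the failure of (b) with the typical event described at the start of the proof. On $F$, for every $t\in[\ell-4s,\ell-3s]$, the set $\{f_n+t\ge0\}\cap\Lambda$ has two distinct clusters that touch $c(L/n)^d$ common points of the window. By \eqref{eq:thick}, each has volume at least $cL^dn^{-2d}$. If $x$ lies in one and $x'$ in the other, all the common points are pivotal for $\{x\lr x'\text{ in }\Lambda\}$. Integrating \eqref{eq:russo} over $x,x'\in\Lambda$ and over $t$ gives
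\[
cs\,(L^dn^{-2d})^2(L/n)^d\,\P[F]\le n^{C_1}|\Lambda|^2.
\]
Hence $\P[F]\le Cn^{C_1+5d}L^{-d}\le C/L$. The total probability of failure is at most $L^{-1/2}$ for large $n$.
\end{proof}

\paragraph{Good sites above $\ell_*$.}
Given $\ell>\ell_*$, fix $s$, $n$ and $L$ as in Proposition~\ref{prop:crit}, with $L$ large. Apply Lemma~\ref{lem:ren}, with $K+1$ in place of $K$, to the set of functions satisfying (a)--(c). Let $Q_x=B_{L/2}(Lx)$ be the \emph{cell} of $x\in\Z^d$.

A \emph{core at $x$} for a function $g$ is a path-connected subset of $\{g+\ell-7s\ge0\}\cap B_{KL}(Lx)$ that is dense around $Lx$. Every core at $x$ meets $Q_x$, because $4^{-d}>5^{-d}$. Cores at equal or neighbouring sites touch at least half of either window in common, because $3/4-2\cdot5^{-d}>1/2$. Consequently, if $x$ is good and $|g-f|\le s$ on $B_{(K+1)L}(Lx)$, then:
\begin{enumerate}[(G1)]
\item there is a core at $x$, and $f\ge-L-s$ on $Q_x$;
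\item every core at $x$ is connected in $\cE(\ell-s)\cap B_{(K+1)L}(Lx)$ to every core at $x$ or at a neighbour of $x$.
\end{enumerate}
Fix $a\in(0,1)$. By Lemma~\ref{lem:ren} and a union bound, typically no bad $*$-path of diameter $cR^a$ meets $B_{2R}$. Planar duality in $\Z^2\times\{0\}^{d-2}$ and (G2) then show that, typically,
\begin{equation}\label{eq:tube}
\cE(\ell)\text{ crosses }[-R,R]\times[-R^a,R^a]^{d-1}\text{ in the long direction}.
\end{equation}

\section{Rates of decay}\label{sec:rates}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use the following observation for both upper bounds. Let $y_1,\dots,y_N$ be $N\ge cR^m$ points, of which at most $C(1+u)^m$ lie in any box of radius $u$. Suppose $h\in L^2$ satisfies $q\star h(y_i)\ge s$ for all $i$. Then
\begin{equation}\label{eq:energy}
\|h\|_2^2\ge c'\Psi_m(R).
\end{equation}
Indeed, after discarding points we may assume $N\asymp R^m$. The $j$-th nearest point to $y_i$ is at distance at least $cj^{1/m}-1$, so $\sum_j\kappa(y_i-y_j)\le C\int_0^Rr^{m-1}\bar\kappa(r)\,dr$. By Cauchy--Schwarz, $s^2N^2\le\|h\|_2^2\sum_{i,j}\kappa(y_i-y_j)$, and \eqref{eq:energy} follows.

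\medskip\noindent\textbf{Step 1:} \emph{Levels below $\ell_*$.}
Let $s>0$ with $\ell+2s<\ell_*$. Apply Lemma~\ref{lem:ren}, for a suitable large $L$, to the set of $g$ such that $\{g+\ell+2s\ge0\}$ does not join $B_L$ to $\partial B_{2L}$. If $x$ is good, then $\cE(\ell+s)$ does not join $B_L(Lx)$ to $\partial B_{2L}(Lx)$.

Let $T$ be the typical event of the lemma at distance $\lfloor R/(2L)\rfloor$. Suppose that $W\in T$ and that $f+q\star h+\ell$ has an open path from $B_1$ to $\partial B_R$. The cells $B_{L/2}(Lx)$ met by this path contain a $*$-path from $0$, and hence a set $\Gamma$ as in \eqref{eq:frost}. For each $x\in\Gamma$, some point of the path in $B_{2L}(Lx)$ is outside $\cE(\ell+s)$, and there $q\star h>s$.

In particular $h\neq0$, so the one-arm probability is at most $\P[T^{\mathsf c}]$, which is negligible. Furthermore $\|h\|_2^2\ge c\Psi_1(R)$ by \eqref{eq:energy}. As $\P[T]\ge1/2$, isoperimetry gives \eqref{eq:sub}. We have also shown that $\ell_*\le\ell_c$.

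\medskip\noindent\textbf{Step 2:} \emph{Levels above $\ell_*$.}
Let $\ell>\ell_*$ and use the good sites of Section~\ref{sec:glue}, with $g=f$. Put $R'=\lfloor R/(4L)\rfloor$. Let $T$ be the event that, for every $z\in\Z^d$ with $|z|>R'$, every $*$-path from $z$ to $\partial B_{|z|}(z)$ contains a set as in \eqref{eq:frost}, of size at least $c|z|$. By Lemma~\ref{lem:ren}, $T$ is typical.

Let $W\in T$ and $h\in L^2$. Call $x$ \emph{usable} if it is good and $q\star h\ge-s$ on $B_{(K+1)L}(Lx)$. By (G1) and (G2), an infinite usable path starting in $B_{2R'}$ connects $B_R$ to infinity in $\{f+q\star h+\ell\ge0\}$.

Fix $v\in\Z^{d-2}$ with $|v|\le R'$, and suppose that the plane $\Z^2\times\{v\}$ has no such path. By planar duality, it contains a $*$-circuit of unusable sites surrounding $[-R',R']^2\times\{v\}$. The circuit passes through some $z=(j,0,v)$ with $j>R'$, and it reaches distance $j$ from $z$. It therefore contains a set $\Gamma_v$ of at least $cR$ good but unusable sites, satisfying the second bound in \eqref{eq:frost}.

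For $h=0$ this is impossible. So $\cE(\ell)$ percolates in a slab with positive probability, and a.s.\ by ergodicity. Hence $\ell_c=\ell_*$.

For general $h$, suppose that $B_R\nlr\infty$ in $\{f+q\star h+\ell\ge0\}$. Then $\Gamma_v$ exists for every $v$. Each of its sites $x$ gives a point of $B_{(K+1)L}(Lx)$ where $q\star h<-s$. There are at least $cR^{d-1}$ such points, and at most $C(1+u)^{d-1}$ of them lie in any box of radius $u$. Now \eqref{eq:energy}, applied to $-h$, and isoperimetry give \eqref{eq:sup}.

\medskip\noindent\textbf{Step 3:} \emph{Finiteness.}
Take $s=1$, $K=2$ and a fixed large $L$ in Lemma~\ref{lem:ren}. At a sufficiently low level, the set $G$ of Step 1 satisfies the hypothesis of the lemma. Step 1 then makes annulus crossings negligible at a lower level, so $\ell_*>-\infty$. For $\ell$ sufficiently high, the set $\{g:g+\ell\ge0\text{ on }B_L\}$ satisfies the hypothesis. The planar argument of Step 2 then shows that $\cE(\ell+1)$ percolates, so $\ell_c<\infty$.

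\medskip\noindent\textbf{Step 4:} \emph{Lower bounds.}
By FKG, a segment of length $R$ is open with probability at least $e^{-CR}$, and $\partial B_{2R}$ is closed with probability at least $e^{-CR^{d-1}}$. This settles the cases where $\Psi_m(R)\asymp R^m$.

It remains to treat $\kappa(x)\asymp(1+|x|)^{-\alpha}$ with $\alpha\le m$. For \eqref{eq:sub}, let $m=1$ and $\Sigma=[-2R,2R]e_1$. For \eqref{eq:sup}, let $m=d-1$ and $\Sigma=\partial B_{2R}$. Let $\nu$ be the uniform probability measure on $\Sigma$. Direct integration gives $\kappa\star\nu\asymp1/\Psi_m(R)$ on $\Sigma^+:=\Sigma+B_{2\sqrt R}$. So a multiple $h$ of $q\star\nu$ satisfies
\[
\|h\|_2^2\le C\Psi_m(R),\qquad q\star h\ge|\ell-\ell_c|+1\text{ on }\Sigma^+.
\]
By the Cameron--Martin formula and Cauchy--Schwarz, $\P[W\in E]\ge e^{-\|h\|_2^2}\,\P[W\pm h\in E]^2$ for every event $E$.

In the first case, \eqref{eq:tube} at level $\ell_c+1$ shows that $f+q\star h+\ell$ typically has an open path of diameter $4R$ in $\Sigma^+$. So $\cE(\ell)$ has such a path with probability at least $e^{-C\Psi_1(R)}$. A union bound over its starting unit box gives the lower bound in \eqref{eq:sub}, because $\log R=o(\Psi_1(R))$.

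In the second case, Step 1 at level $\ell_c-1$ shows that $f-q\star h+\ell$ typically has no open path across the shell $\Sigma^+$. This gives the lower bound in \eqref{eq:sup}.
\end{proof}

\section{Local uniqueness}\label{sec:uniq}

Fix $\ell>\ell_c=\ell_*$, and keep $s$, $L$, the good sites and the cores from Section~\ref{sec:glue}. Let $R$ be large and $r=\lceil R^{1/(10d)}\rceil$. We approximate $f$ by a field
\begin{equation}\label{eq:g}
g=g^\circ+\sum_{w\in\Z^d}Z_w\,\varphi(\cdot-Lw).
\end{equation}
Here the $Z_w$ are independent standard Gaussians, independent of the continuous field $g^\circ$. The function $\varphi\ge0$ is continuous and supported in $B_r$, and $\varphi\ge c>0$ on $Q_0$, with $c$ independent of $R$. We require that typically $|f-g|\le\eta$ on $B_{2R}$, for an accuracy $\eta\le s$ described next.

\smallskip\noindent\emph{General case.} Let $\eta\in(0,s]$ be a constant. Take $g=f_r$, $Z_w=L^{-d/2}W(Q_w)$ and $\varphi=L^{-d/2}q_r\star1_{Q_0}$. By (ii), $\varphi\ge(2\sqrt L)^{-d}\int_{B_{L/2}}q$ on $Q_0$, which is positive as $L$ is large.

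\smallskip\noindent\emph{Under the spectral condition.} Let $\eta=R^{-\lambda}$, for any fixed $\lambda$. Let $\psi$ be a real Schwartz function that does not vanish on $Q_0$ and whose Fourier transform is supported in a sufficiently small neighbourhood of $0$. Put $\varphi_0=\delta\psi^2$. By Poisson summation, $\sum_wZ_w\varphi_0(\cdot-Lw)$ is stationary, with spectral density $L^{-d}|\hat\varphi_0|^2$. For small $\delta$ this is at most $|\hat q|^2$. On a suitable probability space we may thus write $f=g^\circ+\sum_wZ_w\varphi_0(\cdot-Lw)$, with $g^\circ$ independent of the $Z_w$. Take $\varphi=\varphi_0\chi(\cdot/r)$. The accuracy $\eta$ follows from the rapid decay of $\varphi_0$.

\smallskip
Typically there is a connected set $\cG$ of good sites, with $L\cG\subset B_{1.4R}$, that meets every path of diameter at least $r$ whose sites $x$ satisfy $Lx\in B_{1.3R}$. To see this, note that typically all bad $*$-clusters in this region have diameter less than $r/2$. Fill each of them by adding the sites that it separates from infinity. The maximal filled clusters are pairwise non-adjacent, so every path of diameter at least $r$ has a site outside all of them. The outer $*$-boundary of a finite $*$-connected set is connected \cite{Tim}, and for a bad cluster it consists of good sites. So any two sites outside the filled clusters are joined by a good path, obtained from an arbitrary path by detours along these boundaries.

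Let $\mathcal T$ be the typical event that $\cG$ exists, that $|f-g|\le\eta$ on $B_{2R}$, that the first two derivatives of $f$ are at most $\log R$ there, and that $|Z_w|\le(\log R)^{2/3}$ whenever $Lw\in B_{2R}$.

Call a set \emph{anchored} if it contains a core for $g$ at each site of some path of diameter at least $r$. On $\mathcal T$, an anchored subset of $B_{1.2R}$ contains a core at a site of $\cG$. By (G1) and (G2), all cores at sites of $\cG$ are connected in $\cE(\ell-s)\cap B_{3R/2}$.

\begin{lemma}\label{lem:anchor}
Uniformly in $x\in B_R$, it is typical that the cluster of $x$ in $\{g+\ell+2\eta\ge0\}\cap B_{R/30}(x)$ either is anchored or does not reach $\partial B_{R/30}(x)$.
\end{lemma}

\begin{proof}
Clusters in this proof are those of $g+\ell+2\eta$. Fix an integer $m$ and let $\rho_i=iR/(30m)$. Let $E_i$ be the event that the cluster of $x$ in $B_{\rho_i}(x)$ reaches $\partial B_{\rho_i}(x)$ and is not anchored. These events decrease with $i$. We show that, for large $R$ and $1\le i<m$,
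\begin{equation}\label{eq:gain}
\P[E_{i+1}\cap\mathcal T]\le R^{-1/4}\,\P[E_i].
\end{equation}
Then $\P[E_m]\le R^{-(m-1)/4}+m\P[\mathcal T^{\mathsf c}]$, and the lemma follows because $m$ is arbitrary.

\medskip\noindent\textbf{Step 1:} \emph{Choice of a shell.}
Let $u=10KLr$ and $J=\lceil(d+1)\log_2R\rceil$. For $0\le j\le J$, let $\cC_j$ be the cluster of $x$ in $B_{\rho_{i+1}-ju}(x)$. Let $X_j$ count the sites $w$ such that $|Lw-x|>\rho_i+ju$ and $Q_w$ meets $\cC_j$. On $E_{i+1}$ we have $R^{d+1}>X_0\ge\dots\ge X_J\ge R^{0.9}$. Hence there are $j<J$ and a power of two $\nu\ge R^{0.9}/2$ with
\begin{equation}\label{eq:shell}
X_j<2\nu,\qquad X_{j+1}\ge\nu/2.
\end{equation}
There are $O(\log^2R)$ relevant pairs $(j,\nu)$, and we fix one.

Call $w$ \emph{free} if $|Lw-x|>\rho_i+(j+\frac12)u$. Let $\mathcal F$ be generated by $g^\circ$ and by the $Z_w$ that are not free. Then $E_i\in\mathcal F$. Consider the event
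\[
\cA:=\{\cC_j\text{ is anchored}\}\cup\{X_j\ge2\nu\},
\]
which is increasing in the $Z_w$.

\medskip\noindent\textbf{Step 2:} \emph{Upper bound on the influences.}
Given $\mathcal F$, explore $\cC_j$ as follows. A cell is \emph{known} once every free $Z_w$ that affects it has been read. As long as the cluster of $x$ in the known part of $B_{\rho_{i+1}-ju}(x)$ meets an unknown cell, read the at most $(3r)^d$ free variables that affect that cell. Every cell treated in this way is counted by $X_j$. So $\cA$ is determined after at most $2\nu$ steps, and we stop there.

The unread variables are centred given the exploration, and the running sum of the variables read is a martingale. Therefore
\begin{equation}\label{eq:os}
\sum_{w\text{ free}}\E[1_\cA Z_w\mid\mathcal F]=\E\Big[1_\cA\sum_{w\text{ read}}Z_w\ \Big|\ \mathcal F\Big]\le\big(2\nu(3r)^d\big)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 3:} \emph{Lower bound on the influences.}
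By (G1), there is a constant $M_0$ such that, on $\mathcal T$, raising $Z_w$ by $M_0$ opens the whole cell $Q_w$ for any $w\in\cG$. Call a free site $w$ \emph{decisive} if $|Z_w|\le(\log R)^{2/3}$, $\cA$ fails, and $\cA$ holds after $Z_w$ is raised by $M_0$.

Suppose that $E_{i+1}$, $\mathcal T$ and \eqref{eq:shell} hold, so that $\cA$ fails. Each site $w'$ counted by $X_{j+1}$ starts a path to $\partial B_r(w')$ all of whose cells meet $\cC_{j+1}$. So there is $w\in\cG\cap B_r(w')$ such that $Q_w$ meets $\cC_j$, and this $w$ is free.

Raising $Z_w$ by $M_0$ connects $\cC_j$ to a core at $w$. By (G2), it also connects $\cC_j$ to cores along a path in $\cG$ from $w$ to $\partial B_r(w)$. By the choice of $u$, these cores and their connections lie in $B_{\rho_{i+1}-ju}(x)$. Thus $w$ is decisive, and there are at least $\nu/(2(3r)^d)$ decisive sites.

Given all variables other than $Z_w$, the event $\cA$ is a half-line in $Z_w$, with endpoint $\tau$ say. The conditional expectation of $1_\cA Z_w$ is $\Phi'(\tau)$. If $w$ is decisive, then $Z_w\in[\tau-M_0,\tau]$ and $|Z_w|\le(\log R)^{2/3}$. This has conditional probability at most
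\[
M_0\,\Phi'(\tau)\exp\big(M_0(\log R)^{2/3}+M_0^2\big)=R^{o(1)}\Phi'(\tau).
\]
By \eqref{eq:os} and Markov's inequality, the probability given $\mathcal F$ that $E_{i+1}$, $\mathcal T$ and \eqref{eq:shell} all hold is at most
\[
R^{o(1)}r^{3d/2}\nu^{-1/2}\le R^{-0.3+o(1)}.
\]
Since $E_{i+1}\subset E_i\in\mathcal F$, summing over $(j,\nu)$ gives \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
A cluster of diameter at least $R$ typically exists by \eqref{eq:tube}. The grid $(\eta/R)\Z^d\cap B_R$ has polynomially many points, so typically $\mathcal T$ holds and the conclusion of Lemma~\ref{lem:anchor} holds at all of them.

On this event, any cluster of $\cE(\ell)\cap B_R$ of diameter at least $R/10$ is joined to a nearby grid point $x$ by a segment in $\cE(\ell+\eta)$. The cluster of $x$ for $g+\ell+2\eta$ then reaches $\partial B_{R/30}(x)$, so it is anchored. Hence all clusters of $\cE(\ell)\cap B_R$ of diameter at least $R/10$ are connected in $\cE(\ell+3\eta)\cap B_{3R/2}$. Taking $\eta=\min(s,(\ell'-\ell)/3)$ proves the first assertion.

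Now assume the spectral condition and take $\eta=R^{-\lambda}$. Suppose that $\mathcal T$ holds and that some $y\in B_{1.9R}$ satisfies
\begin{equation}\label{eq:critpt}
|f(y)+\ell|\le3\eta,\qquad\|\nabla f(y)\|_2\le\sqrt\eta.
\end{equation}
At the nearest point of $\sqrt\eta\,\Z^d$ we then have $|f+\ell|\le C\eta\log R$ and $|\nabla f|\le C\sqrt\eta\log R$. The Gaussian vector $(f(0),\nabla f(0))$ is non-degenerate because $f$ has a spectral density. So this situation has probability at most
\[
C(R/\sqrt\eta)^d\,\eta^{1+d/2}(\log R)^{d+1}\le R^{d+1-\lambda}.
\]

If no $y$ satisfies \eqref{eq:critpt}, move each point of $\cE(\ell+3\eta)\cap B_{3R/2}$ along the gradient flow of $f$ until it enters $\cE(\ell)$. This map is continuous, fixes the points of $\cE(\ell)$, and moves no point by more than $3\sqrt\eta$. It turns the connections found above into connections in $\cE(\ell)\cap B_{2R}$. As $\lambda$ is arbitrary, $U_R(\ell,\ell)$ is typical.

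Finally, $\bigcap_{j\ge0}U_{2^jR}(\ell,\ell)$ is also typical. On this event, a cluster joining $B_1$ to $\partial B_R$ contains the large cluster of $B_{2^jR}$ for every $j$, so it is unbounded. This proves the last assertion.
\end{proof}

\end{document}
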